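\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BC{\mathbb C}
\def\calA{\mathcal A}\def\calF{\mathcal F}\def\calI{\mathcal I}
\def\calM{\mathcal M}\def\calQ{\mathcal Q}\def\calR{\mathcal R}
\def\calV{\mathcal V}
\def\e{\mathbf e}\def\tq{\widetilde q}\def\ve{\varepsilon}
\def\om{\omega}\def\z{\zeta}\def\pt{\partial}\def\bn{\mathbf n}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Li{\operatorname{Li}}\def\dist{\operatorname{dist}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\begin{document}
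\title{Resurgence and summability for all hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the perturbative series of every hyperbolic knot is resurgent and
Borel summable, and that its Borel sums are $\BZ[q^{\pm1}]$-linear combinations
of regularised state integrals. This extends the theorem of Fantini--Wheeler on
$4_1$ and $5_2$ from one integration variable to any number. We also show that
Stokes rays arise only from solutions of the gluing equations, possibly at
infinity, and that non-degenerate solutions have integral Stokes constants.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

An ideal triangulation of the complement of a hyperbolic knot $K$ determines a
formal power series $\Phi_K(\hbar)$ with coefficients in the trace field. It is
a formal Gaussian integral with one quantum dilogarithm for each
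tetrahedron~\cite{Hi,DG}. The series is a topological invariant~\cite{GSW}, and
it is expected to give the asymptotics of the Kashaev invariant to all orders.

\medskip

Garoufalidis~\cite{Ga} conjectured that series of this kind are resurgent, with
singularities governed by the Chern--Simons invariants of parabolic
representations. Garoufalidis--Gu--Mari\~no~\cite{GGM} predicted further that
their Borel sums are combinations of the state integrals of
Andersen--Kashaev~\cite{AK}, with integral Stokes constants.
Fantini--Wheeler~\cite{FW} proved summability, and the description by state
integrals, for a family of one-dimensional integrals which covers the knots
$4_1$ and $5_2$. Further work of theirs with Andersen and Kontsevich has been
announced in lectures~\cite{Fa}; we know of no written account of it. Here we
treat integrals of any dimension, and so all knots.

\begin{theorem}\label{thm:knots}
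For every hyperbolic knot $K$, the Borel transform of $\Phi_K$ continues
analytically along all paths that avoid a certain finite union of cosets of
$4\pi^2\BZ$. In every non-real direction that avoids this set, $\Phi_K$ is
Borel--Laplace summable. Up to an elementary factor, its sum is a
$\BZ[q^{\pm1}]$-linear combination of regularised state integrals.
\end{theorem}

The proof applies equally to all cusped hyperbolic three-manifolds. No
assumption is made on the other solutions of the gluing equations. They may be
degenerate, come in families, or escape to infinity.

\subsection{Deforming the volume in several variables}
Put $\e(z)=\exp(2\pi iz)$. Let $L(z)=\Li_2(\e(z))/(2\pi i)^2$, continued from
the upper half plane to $\BC\setminus((-\infty,-1]\cup[0,\infty))$. Fix a
symmetric rational $N\times N$ matrix $A$, and vectors $B\in\BZ_{>0}^N$ and
$u,m\in\BQ^N$. For $\ell\in\BZ^N$ put
\[
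 V^\ell(z)=\sum_{j=1}^NB_jL(z_j-\ell_j)+\tfrac12z^tAz+u\cdot z .
\]
Let $\calA$ be the group of functions $n\cdot z+k$ with $n\in\BZ^N$ and
$k\in\BZ$. The monodromy of $L$ around $k\in\BZ$ adds $\pm(z-k)$. Hence the
germs of the functions $V^\ell+f$, $f\in\calA$, form a covering
\[
 \pi:\Sigma\longrightarrow E=(\BC\setminus\BZ)^N
\]
with deck group $\calA$, whose action we write as $p\mapsto p+f$. The germs
define a holomorphic function $V:\Sigma\to\BC$. Fix an even integer $d>0$ with
$dA$, $du$ and $dm$ integral. Translations by $d\BZ^N$ lift to $\Sigma$ and
preserve $V$.

To account for critical points at infinity, put
\[
 \rho_j=\min\{1,\dist(z_j,\BZ)\},\qquad
 \Lambda=1+\sum_j\big(|\Im z_j|+\log(1/\rho_j)\big).
\]
A sequence in $\Sigma$ is \emph{almost critical} if $\Lambda|\nabla V|\to0$,
and \emph{weakly critical} if $\Lambda\sum_j\rho_j|\pt_jV|\to0$. Let
$\calV_\circ$ and $\calV$ be the sets of limits of $V$ along sequences of the
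first and second kind. Thus
\[
 \{\text{critical values of }V\}\subseteq\calV_\circ\subseteq\calV .
\]
Both $\calV_\circ$ and $\calV$ are finite unions of cosets of $\BZ$
(Proposition~\ref{prop:finite}). We call $v\in\BC$ a \emph{Morse value} if every
almost critical sequence with $V\to v$ has a subsequence that converges, modulo
$d\BZ^N$, to a non-degenerate critical point. In particular, every
$v\notin\calV_\circ$ is a Morse value.

Let $\hbar=-2\pi i/\tau$. With $\mathrm B_k$ the Bernoulli polynomials, put
\[
 \widehat a(z,\tau)=\exp\Big(-\sum_{k\ge1}\frac{\mathrm B_{2k}(1/2)}{(2k)!}
 \Li_{2-2k}(\e(z))\,\hbar^{2k-1}\Big).
\]
Formal Gaussian integration at a non-degenerate critical point $p$ defines, up
to a sign fixed by an orientation,
\be\label{eq:series}
 \Phi_p(\tau)=\e(-\tau V(p))\int\e(\tau V+m\cdot z)
 \prod_j\widehat a(z_j,\tau)^{B_j}\,dz\ \in\ \tau^{-N/2}\BC[[\tau^{-1}]].
\ee

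\subsection{State integrals}
Let $q=\e(\tau)$ and $\tq=\e(-1/\tau)$. We use Faddeev's quantum dilogarithm
$\Phi_{\mathsf b}$, with $\mathsf b^2=\tau$, in the form
\[
 \psi(z;\tau)=\Phi_{\mathsf b}\big(i\mathsf b(z+\tfrac12)\big)
 =\frac{(-q\,\e(\tau z);q)_\infty}{(\tq^{1/2}\e(z);\tq)_\infty},
\]
where the product formula holds for $\Im\tau>0$. This function is meromorphic
for $\tau\in\BC\setminus\BR_{\le0}$. Its poles are at
$z\in\BZ_{\ge0}+(\frac12+\BZ_{\ge0})/\tau$, and
\be\label{eq:fe}
 \psi(z-1;\tau)=(1+\e(\tau z))\,\psi(z;\tau);
\ee
see~\cite{AK,GK}. For $\ell,n\in\BZ^N$ and $\ve>0$, define
\begin{align*}
 F_\ell(z;\tau)&=\e\big(\tau(\tfrac12z^tAz+u\cdot z)+m\cdot z\big)
 \prod_j\psi(z_j-\ell_j;\tau)^{B_j},\\
 \calI_n^\ve(\tau)&=\int_{(-\frac12+\frac i{\sqrt\tau}\BR)^N}
 F_0(z;\tau)\,\e(\tau n\cdot z)\,
 \exp\Big(\ve\tau\sum_j(z_j+\tfrac12)^2\Big)\,dz .
\end{align*}
The last factor is a Gaussian on the contour. It is needed because for general
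$A$ the integral with $\ve=0$ need not converge. By a \emph{combination of
regularised state integrals} we mean a limit
\be\label{eq:comb}
 \lim_{\ve\to0^+}\sum_nP_n(q)\,\calI_n^\ve(\tau),
\ee
where the sum is finite and the $P_n\in\BZ[q^{\pm1}]$ do not depend on $\ve$.

\subsection{Proving resurgence and summability}
The Borel transform $\Phi\mapsto\widehat\Phi$ sends $(-2\pi i\tau)^{-s}$ to
$\z^{s-1}/\Gamma(s)$. A \emph{direction} is a complex number $\om$ of modulus
one. The series $\Phi$ is summable in the direction $\om$ if $\widehat\Phi$
extends, with at most exponential growth, to an open sector around
$\BR_{>0}\om$. Its sum is
\[
 s_\om\Phi(\tau)=\int_0^{\om\infty}\e(\tau\z)\widehat\Phi(\z)\,d\z,
 \qquad\tau\in H_\om=\{\Im(\tau\om)>0\}.
\]
All statements about functions of $\tau$ refer to large $|\tau|$ in closed
subsectors. By Watson's theorem~\cite[Ch.~5]{MS}, $\Phi$ is summable in the
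direction $\om$ exactly when it is the Gevrey-1 expansion of a function on an
open sector containing $\overline H_\om\setminus\{0\}$. That function is then
$s_\om\Phi$.

\begin{theorem}\label{thm:main}
Let $p_0$ be a non-degenerate critical point of $V$, and let $v_0=V(p_0)$.
\begin{enumerate}
\item[(a)] The germ $\widehat\Phi_{p_0}$ continues analytically along every
path that avoids $\calV-v_0$.
\item[(b)] Suppose that $\Im\om>0$ and that the ray $v_0+\BR_{>0}\om$ misses
$\calV_\circ$. Then $\Phi_{p_0}$ is summable in the direction $\om$, and
$\e(\tau v_0)s_\om\Phi_{p_0}$ has the form~\eqref{eq:comb}. It extends
holomorphically to large $\tau$ in every closed subsector of $|\arg\tau|<\pi$.
\item[(c)] Suppose that $\Im\om>0$ and that this ray consists of Morse values.
If $\om_-$ and $\om_+$ are close to $\om$ and on opposite sides of it, then
\[
 s_{\om_-}\Phi_{p_0}=s_{\om_+}\Phi_{p_0}
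 +\sum_pS_p\,\e\big(\tau(V(p)-v_0)\big)\,s_{\om_+}\Phi_p,\qquad S_p\in\BZ .
\]
The sum is over the finitely many critical points, modulo $d\BZ^N$, whose
values lie on the ray.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:lower}
Complex conjugation, together with $z\mapsto-\bar z$ and
$\tau\mapsto-\bar\tau$, replaces $u$ by $-u$ and $\om$ by $\bar\om$. So (b) and
(c) also hold for $\Im\om<0$, with the conjugate state integrals. From now on
all directions have $\Im\om>0$.
\end{remark}

Some of the conjectural picture remains open. The points of
$\calV\setminus\calV_\circ$ cause no Stokes phenomenon in non-real directions,
but we do not prove that they are regular on every sheet of $\widehat\Phi_{p_0}$.
We do not identify the values that come from solutions at infinity with
Chern--Simons invariants; Section~\ref{sec:noinf} gives a test that excludes
such solutions. Nor do we relate the Stokes constants to the 3D-index.

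\medskip

Several ideas come from earlier work. Part (a) starts from the Borel transform
of $\log\widehat a$ found by Garoufalidis--Kashaev~\cite{GK}. It adapts
Sauzin's method for iterated convolutions~\cite{Sa} to poles that move with the
variables of integration. For (b), the idea of changing the integrand from one
strip to the next, and then correcting the errors, is that of~\cite{FW}. We
replace their algorithm by a homological argument, in the spirit of the
filtered local systems of Kontsevich--Soibelman~\cite{KS}. The sets
$\calV_\circ$ and $\calV$ are modelled on the asymptotic critical values of a
polynomial~\cite{KOS}.

\medskip

Section~\ref{sec:borel} proves (a). Section~\ref{sec:homology} sets up a
homology theory whose classes give state integrals, and Section~\ref{sec:asym}
uses it to prove (b) and (c). Section~\ref{sec:ex} deduces
Theorem~\ref{thm:knots} and returns to one variable. The appendices contain the
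finiteness of $\calV/\BZ$ and the estimates for $\psi$.

\section{Continuing the Borel transform}\label{sec:borel}

We write $\widehat\Phi_{p_0}$ as an infinite sum of finite-dimensional periods.
We then continue all of them along a given path, with bounds that can be summed.

\subsection{A sum of periods}
Let $g(z)=L''(z)=\e(z)/(1-\e(z))$. This function is bounded where
$\dist(z,\BZ)$ is bounded below. By~\cite[Thm.~1.1]{GK}, the Borel transform of
$\log\widehat a(z,\tau)$ is
\be\label{eq:G}
 G(z,\xi)=\sum_{n\ne0}\frac{(-1)^n}{n^2}\,g\Big(z+\frac\xi n\Big).
\ee
A \emph{label} of length $k\ge0$ is a list $\bn=(j_i,n_i)_{i=1}^k$ with
$1\le j_i\le N$ and $n_i\in\BZ\setminus\{0\}$. For $(p,\xi)\in\Sigma\times\BC^k$
put $w_i=z_{j_i}+\xi_i/n_i$. On the open set where no $w_i$ is an integer,
consider
\[
 \Theta=V(p)-v_0+\sum_i\xi_i,\qquad
 \Omega=\e(m\cdot z)\prod_ig(w_i)\,dz\,d\xi .
\]
Choose coordinates $y$ near $p_0$ with $V-v_0=\sum y_j^2$. For small $\z$, let
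$\Delta(\z)$ be the chain
\[
 (y,\xi)=(\sqrt\z\,r,\z s),\qquad r\in\BR^N,\quad s\in\BR_{\ge0}^k,\quad
 |r|^2+\textstyle\sum s_i\le1 .
\]
Expanding the exponential in $\widehat a$ gives
\be\label{eq:periods}
 \int_0^\z\widehat\Phi_{p_0}=\sum_{k\ge0}\frac1{k!}\sum_{\bn}
 \Big(\prod_{i=1}^k\frac{(-1)^{n_i}B_{j_i}}{n_i^2}\Big)\varphi_\bn(\z),
 \qquad\varphi_\bn(\z)=\int_{\Delta(\z)}\Omega .
\ee
Indeed, by Dirichlet's integral, the Laplace transform of
$\frac d{d\z}\int_{\Delta(\z)}y^\alpha\xi^\beta\,dy\,d\xi$ is the moment of
$y^\alpha\xi^\beta$ against $\e(\tau\Theta)$. Also $|\varphi_\bn|\le C^{k+1}$
for small $\z$, so the right side converges uniformly.

\subsection{A vector field}
Let $\chi$ be the piecewise linear function that equals $1$ on $[0,\frac14]$
and $0$ on $[\frac12,\infty)$. Put
\[
 \delta_i=\dist(w_i,\BZ),\qquad\eta_i=\min\{|\xi_i|,|n_i|\delta_i\},\qquad
 \chi_i=\chi(\delta_i/\rho_{j_i}).
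\]
Call $i$ \emph{active} if $|n_i|\rho_{j_i}\le2|\xi_i|$. Since
$\rho_{j_i}\le\delta_i+|\xi_i/n_i|$, an inactive index has $\chi_i=0$ and
$\eta_i=|\xi_i|$. Define
\[
 P_j=\pt_jV-\sum_{i:\,j_i=j}\chi_in_i,\qquad
 D=\Lambda^2\sum_j\rho_j^2|P_j|^2+\Lambda\sum_i\eta_i .
\]
Where $D>0$, let $X$ be the locally Lipschitz vector field with components
\be\label{eq:X}
 X(z_j)=\frac{\Lambda^2\rho_j^2\,\overline{P_j}}D,\qquad
 X(\xi_i)=-\chi_in_iX(z_{j_i})+\frac{\Lambda\eta_i}D .
\ee
Then $X(\Theta)=1$, and $X$ is tangent to each hyperplane $\xi_i=0$.

\begin{lemma}\label{lem:D}
For every compact $Z\subset\BC\setminus\calV$ there is an $\ve>0$, independent
of the label, such that $D\ge\ve$ whenever $v_0+\Theta\in Z$.
\end{lemma}

\begin{proof}
Let $I=\{i:\eta_i<|\xi_i|\}$, let $k_i$ be an integer nearest to $w_i$, and put
\[
 p'=p+\sum_{i\in I}n_i(k_i-z_{j_i}).
\]
Then $|v_0+\Theta-V(p')|\le\sum\eta_i\le D$. If $i\in I$ and $\chi_i\ne1$, then
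$\rho_{j_i}|n_i|\le4|n_i|\delta_i=4\eta_i$. If $i\notin I$ and $\chi_i\ne0$,
then $i$ is active and $\rho_{j_i}|n_i|\le2\eta_i$. Comparing $P_j$ with
$\pt_jV(p')$ therefore gives
\[
 \Lambda\sum_j\rho_j|\pt_jV(p')|\le\sqrt{ND}+4D .
\]
If the lemma failed, the points $p'$ would give a weakly critical sequence with
$V(p')$ tending to a point of $Z$.
\end{proof}

Let $\gamma:[0,1]\to\BC\setminus(\calV-v_0)$ be a piecewise smooth path that
starts at a fixed point near $0$. Let $\sigma$ be the face of
$\Delta(\gamma(0))$ on which $\Theta=\gamma(0)$. We give $\BC^{N+k}$ the
$\ell^1$-norm. Below, $C$ denotes constants that are independent of the label
and locally uniform in $\gamma$.

\begin{lemma}\label{lem:flow}
The trajectories of $\dot\gamma(t)X$ that start on $\sigma$ exist for
$0\le t\le1$. Along them $|z|\le C$ and $\delta_i\ge1/C$, and the flow has
local Lipschitz constant at most $C$.
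\end{lemma}

\begin{proof}
Along a trajectory $\Theta=\gamma(t)$, so $D\ge\ve$. Hence
$|\dot z_j|\le C\Lambda\rho_j$, which gives $|\dot\Lambda|\le C\Lambda$. It
follows that $\Lambda\le C$, $\rho_j\ge1/C$ and $|\dot z|\le C$. So $p$ stays in
a fixed compact subset of $\Sigma$.

Next, $\sum_{\rm active}|n_i|\le C\|\xi\|_1$ and $\sum\Lambda\eta_i/D\le1$.
Therefore $\|\dot\xi\|_1\le C(1+\|\xi\|_1)$, and so
\be\label{eq:active}
 \|\xi\|_1\le C,\qquad\sum_{i\text{ active}}|n_i|\le C .
\ee
If $\delta_i\le\rho_{j_i}/4$, then $\chi_i=1$ and
$|\dot w_i|\le C\eta_i/|n_i|\le C\delta_i$. Hence $\delta_i\ge1/C$. These bounds
keep the trajectory in a compact part of the domain of $X$, so it exists for
all $t\in[0,1]$.

For an active index, the differentials of $\eta_i$ and $n_i\chi_i$ are bounded
by $C(|d\xi_i|+|n_i||dz|)$. For an inactive index they are bounded by
$|d\xi_i|$. Summing over $i$ and using~\eqref{eq:active}, we find that $P_j$,
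$D$, and the vectors $(\eta_i)_i$ and $(n_i\chi_i)_i$ are bounded and locally
Lipschitz with constant $C$. The same then holds for $X$, and Gronwall's
inequality bounds the flow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}
Define $\varphi_\bn(\gamma)$ as the integral of $\Omega$ over the union of
$\Delta(\gamma(0))$ and the Lipschitz chain swept out by $\sigma$. The form
$\Omega$ is closed, and it vanishes on the hypersurfaces $\xi_i=0$ and
$\Theta=\text{const}$. By Stokes' theorem, $\varphi_\bn(\gamma)$ depends only
on the homotopy class of $\gamma$, and it agrees with~\eqref{eq:periods} for
paths near $0$.

So $\varphi_\bn$ is a locally Lipschitz function on the universal cover of
$\BC\setminus(\calV-v_0)$. Its derivative along a path is $\dot\gamma$ times
the integral of $\Omega/d\Theta$ over the transported face. By Stokes' theorem
again, that integral depends only on the point of the cover. Hence
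$\varphi_\bn$ satisfies the Cauchy--Riemann equations and is holomorphic.

For $k\ge1$, parametrise $\sigma$ by $(r,s_1,\dots,s_{k-1})$. These parameters
range over a set of volume at most $2^N$. By Lemma~\ref{lem:flow}, every partial
derivative of the swept chain has $\ell^1$-norm at most $C$. A determinant is at
most the product of the $\ell^1$-norms of its columns, and $|g(w_i)|\le C$.
Therefore $|\varphi_\bn(\gamma)|\le C^{k+1}$. The series~\eqref{eq:periods} is
thus dominated by
\[
 C\sum_{k\ge0}\frac1{k!}\Big(C\sum_jB_j\sum_{n\ne0}\frac1{n^2}\Big)^k<\infty ,
\]
and it converges locally uniformly on the universal cover.\qed

\section{Turning thimbles into state integrals}\label{sec:homology}

The function $\psi$ follows one branch of $L$ in each strip, whereas a thimble
may cross many strips. We therefore use chains whose coefficients are
integrands.

\subsection{Sheaves of integrands}
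Let $\calR$ be the ring spanned over $\BZ$ by the $\e(\tau f)$, $f\in\calA$.
By~\eqref{eq:fe}, the module $\calR F_\ell$ grows when an entry of $\ell$
decreases. Call $\ell$ \emph{admissible} at $z\in E$ if $\ell_j-1<z_j<\ell_j$
whenever $z_j$ is real. Each $p\in\pi^{-1}(z)$ is then the germ of $V^\ell+f$
for a unique $f\in\calA$, and we put
\[
 F_p^\ell=\e(\tau f)F_\ell .
\]
For non-real $z_j$ and $k\in\BZ$, let $f_{j,k}=\pm(z_j-k)$, with the sign that
makes $\Im f_{j,k}>0$. The difference $L(z-1)-L(z)$ is $0$ in the upper half
plane and $z$ in the lower one. So~\eqref{eq:fe} gives
\be\label{eq:change}
 F_p^{\ell+e_j}=\big(1+\e(\tau f_{j,\ell_j})\big)^{B_j}F_p^\ell,\qquad
 \e(\tau f)F_p^\ell=F_{p+f}^\ell .
\ee

Let $\calM_z$ be the union of the $\calR F_\ell$ over all $\ell$ admissible at
$z$. The \emph{height} of $s=\sum s_pF_p^\ell$ is
$\min\{\Im V(p):s_p\ne0\}$. By~\eqref{eq:change} it does not depend on $\ell$,
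and so it is continuous in $z$. We obtain subsheaves $\calM^{>R}\subset\calM$ of
a constant sheaf on $E$, the first consisting of the elements of height greater
than $R$. Put
\[
 \calQ_R=\calM/\calM^{>R}.
\]
Modulo $\calM^{>R}$, the factor in~\eqref{eq:change} is inverted by a finite
geometric series. Hence, for every admissible $\ell$, the $F_p^\ell$ with
$\Im V(p)\le R$ form a basis of the stalk of $\calQ_R$.

Given a direction $\om$, write $z=a+\om b$ with $a,b\in\BR^N$. The vector
$\ell(\om,z)=(\lfloor a_j\rfloor+1)_j$ is admissible, and we put
$F_p^\om=F_p^{\ell(\om,z)}$. For $\tau\in H_\om$ the function $F_\ell$ is
holomorphic where all $a_j<\ell_j$. By Lemma~\ref{lem:psi}(a),
\be\label{eq:bound}
 |F_p^\om|\le C\,|\e(\tau V(p)+m\cdot z)|
\ee
in closed subsectors of $H_\om$, provided that the $\rho_j$ are bounded below.

The hyperplanes $a_j\in\BZ$ are called \emph{walls}. If $p$ lies over the wall
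$a_j=k$, we call $p+f_{j,k}$ a \emph{jump} of $p$. It satisfies
\be\label{eq:jump}
 V(p+f_{j,k})=V(p)+|z_j-k|\,\om .
\ee
Let $U\subset\Sigma$ be open and contain the jumps of its points. The groups
spanned by the $F_p^\om$ with $p\in U$ are the stalks of a subsheaf
$\calM^\om(U)\subset\calM$. This holds because, by~\eqref{eq:change}, rewriting
$F_p^\om$ on the other side of a wall adds only terms close to iterated jumps of
$p$.

An open set $W\subset\BC$ is \emph{$\om$-stable} if
$W+\BR_{\ge0}\om\subset W$. For such a set we write
$\calM^\om(W)=\calM^\om(V^{-1}W)$, and we let $\calQ_R(W)$ be its image in
$\calQ_R$. If $W$ is stable for both $\om$ and $\om'$, the two images agree.
Indeed, the factors~\eqref{eq:change} that relate $F_p^\om$ to $F_p^{\om'}$
have $f_{j,k}(z)$ in the convex cone spanned by $\om$ and $\om'$.

\subsection{Pushing cycles upwards}
For a sheaf $\calF$, let $H_*(\calF)$ be the homology of the complex
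$C_*(\calF)=\bigoplus_\sigma\Gamma(\sigma^*\calF)$, where $\sigma$ runs over
smooth singular simplices. After subdivision, any chain lifts through a
surjection of sheaves. So short exact sequences of sheaves give long exact
sequences in homology. A chain $c=\sum\sigma\otimes s$ in $C_N(\calM)$ has an
integral $\int_c=\sum\int_\sigma s\,dz$ for $\tau>0$, and this vanishes on
boundaries. For chains in $\calM^\om(\Sigma)$ the same holds for all
$\tau\in H_\om$.

Suppose that $U'\subset U$ are open and that all jumps of points of $U$ lie in
$U'$. Then $F_p^\om\mapsto p$ identifies $\calM^\om(U)/\calM^\om(U')$ with
$\pi_!\BZ_U/\pi_!\BZ_{U'}$, and so
\be\label{eq:graded}
 H_*\big(\calM^\om(U)/\calM^\om(U')\big)=H_*(U,U';\BZ).
\ee

\begin{lemma}\label{lem:push}
Let $W'\subset W$ be $\om$-stable, with $W\setminus W'$ disjoint from $\calV$.
Then $H_*(\calQ_R(W'))\to H_*(\calQ_R(W))$ is an isomorphism. In particular,
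$H_*(\calQ_R(W))=0$ if $W$ misses $\calV$.
\end{lemma}

\begin{proof}
Chains are compact, so we may assume that $W=W'\cup(O+\BR_{\ge0}\om)$ with $O$
relatively compact in the original $W$. Then
$(W\setminus W')\cap\{\Im\z\le R\}$ lies in a compact set $Z$ that misses
$\calV$. Take a smooth $\beta:\BC\to[0,1]$ that equals $1$ on $Z$ and has
compact support in $\BC\setminus\calV$. Let $X$ be the field~\eqref{eq:X} for
the empty label, and consider the flow of $\beta(V)\om X$ on $\Sigma$. It has
$\dot V=\beta(V)\om$. By Lemma~\ref{lem:D} it is complete and satisfies
$|\frac d{dt}\log\Lambda|\le C_1\Im\dot V$ for some $C_1$. For $\lambda>0$ and
$t\le R$ put
\[
 U_t=\{V\in W'\text{ or }\Im V>R\}\ \cup\
 \{V\in W,\ \Im V>t,\ \log\Lambda<\lambda+C_1\Im V\}.
\]
These open sets contain the jumps of their points and are preserved by the
flow. For $t<t'\le R$, the flow carries $U_t$ into $U_{t'}$ within time
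$(t'-t)/\Im\om$. So $H_*(U_t,U_{t'})=0$.

On $U_t\setminus U_{t'}$ we have $\log\Lambda\le\lambda+C_1R$, so the $\rho_j$
are bounded below. By~\eqref{eq:jump} there is a $\delta>0$, depending on
$\lambda$ but not on $t$, such that jumps take $U_t$ into $U_{t'}$ when
$t'-t\le\delta$. By~\eqref{eq:graded} and a finite induction,
$\calM^\om(U_t)/\calM^\om(U_R)$ has no homology for any $t$. For $t$ below
$\inf\Im Z$ and $\lambda\to\infty$, these sheaves exhaust
$\calQ_R(W)/\calQ_R(W')$.
\end{proof}

\subsection{Closing cycles at infinity}
Put $C_0=\frac1{24}\sum_jB_j$, and fix $R_0>2C_0+\max|\Im\calV|$.

\begin{proposition}\label{prop:close}
Let $R\ge R_0$. Every $\alpha\in H_N(\calQ_R)$ determines a function
$\calI_\alpha(\tau)$, which is additive in $\alpha$ and depends only on the
image of $\alpha$ in $H_N(\calQ_{R_0})$. It has the following properties.
\begin{enumerate}
\item[(i)] If $c\in C_N(\calM)$ represents $\alpha$, then
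$\calI_\alpha=\int_c+O(e^{-2\pi(R-2C_0)\tau})$ as $\tau\to+\infty$.
\item[(ii)] It is holomorphic and of exponential type in closed subsectors of
$|\arg\tau|<\pi$.
\item[(iii)] It has the form~\eqref{eq:comb}.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $|L|\le\frac1{24}$ on the closed upper half plane, and
\[
 L(z)+L(-1-z)=-\tfrac12z(z+1)-\tfrac1{12}.
\]
Hence $|V^\ell+f-\Pi|\le C_0$, where $\Pi$ is a real quadratic polynomial that
depends only on $\ell$, $f$ and the signs of the $\Im z_j$. For real $a$ and
$b$,
\be\label{eq:Pi}
 \Pi(a+\om b)=\Pi(a)+\om\,b\cdot\nabla\Pi(a)+\tfrac12\om^2\,b^t\Pi''b .
\ee
If $\Im V>R$ at $a+ib$, then $b\cdot\nabla\Pi(a)>R-C_0>0$. Consequently
$\Im V>t(R-C_0)-C_0$ at $a+itb$ for all $t\ge1$.

(i) The chain $\pt c$ has height greater than $R$. Extend $c$ to a non-compact
cycle $\Gamma$ by attaching the rays $a+itb$, $t\ge1$, to the points of
$\pt c$, with the same coefficients. Along these rays admissibility persists,
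the $\rho_j$ are bounded below, and the volume grows polynomially in $t$. For
$\tau>0$, \eqref{eq:change} and~\eqref{eq:bound} give
$|F_p^\ell|\le C|\e(\tau V(p)+m\cdot z)|$ on them. So
$\calI_\alpha=\int_\Gamma$ converges for large $\tau$ and satisfies (i). If $c$
changes by a boundary, or by a chain of height greater than $R_0$, then $\Gamma$
changes by the boundary of a chain of the same conical shape. By Stokes'
theorem the integral is unchanged.

(ii) Choose $c$ in $C_N(\calM^i(\Sigma))$, which is possible because
$\calM^i(\Sigma)\to\calQ_R$ is onto. Given $\tau$, put
$\om=ie^{-i\arg(\tau)/2}$. Then $\tau\om^2=-|\tau|$ and
$\Im(\tau\om)=|\tau|\cos(\arg(\tau)/2)>0$. Move $\Gamma$ by the map
$a+ib\mapsto a+\om b$, keeping its coefficients. This map preserves $a$ and the
signs of the imaginary parts. So the coefficients lie in $\calM^\om(\Sigma)$,
and their polynomials $\Pi$ are unchanged. By~\eqref{eq:Pi}, on the rays
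\[
 \Im(\tau V)\ge t\,(R-C_0)\Im(\tau\om)-C|\tau| .
\]
With~\eqref{eq:bound}, this shows that the integral converges for large
$|\tau|$ and is $O(e^{C|\tau|})$. By Stokes' theorem it does not change when
$\om$ is replaced by a nearby positive multiple. Locally in $\tau$ we may
therefore take $\om$ to be a constant multiple of $i/\sqrt\tau$, which shows
that the integral is holomorphic.

(iii) Fix $\tau$ and keep the cycle used in (ii). The coordinate $a$ is bounded
on it. Choose $\ell\in d\BZ^N$ with $\ell_j<a_j$ on $\Gamma$ for all $j$. All
coefficients of $\Gamma$ then lie in $\calR F_\ell$. Put $a^0_j=\ell_j-\frac12$,
and multiply the integrand by $\exp(\ve\tau\sum(z_j-a^0_j)^2)$. For
$0<\ve\le1$ this factor is uniformly bounded on $\Gamma$. So the new integral
tends to $\calI_\alpha$ as $\ve\to0$.

For fixed $\ve$, move $a$ linearly to $a^0$. Each $a_j$ decreases, so no pole is
met. By~\eqref{eq:fe} and Lemma~\ref{lem:psi}(a), the coefficients are
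$O(e^{C|b|})$ throughout this homotopy. The Gaussian dominates them, so the
integral does not change. Since $b\ne0$ on $\pt c$, the result is a locally
finite $N$-cycle in $a^0+\om\BR^N$. It has a degree $PF_\ell$, where
$P\in\calR$ does not depend on $\tau$ or $\ve$. Its integral is the integral of
$PF_\ell$, times the Gaussian, over $a^0+\om\BR^N$. Finally,
$F_\ell(z+\ell)=\e(\tau f)F_0(z)$ for some $f\in\calA$. Translating by $\ell$
gives~\eqref{eq:comb}.
\end{proof}

\section{Growth of state integrals and Stokes constants}\label{sec:asym}

For a function $f$ of exponential type in a sector, let
$\mathsf h(\theta)=\limsup_{r\to\infty}r^{-1}\log|f(re^{i\theta})|$ be its
indicator. The Phragm\'en--Lindel\"of theorem~\cite[Ch.~5]{Bo} gives
\be\label{eq:PL}
 \mathsf h(\theta)\le
 \frac{\mathsf h(\theta_1)\sin(\theta_2-\theta)
 +\mathsf h(\theta_2)\sin(\theta-\theta_1)}{\sin(\theta_2-\theta_1)},
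 \qquad\theta_1<\theta<\theta_2<\theta_1+\pi,
\ee
and the corresponding bounds on $f$ are uniform in closed subsectors. We use
the following consequence.
\begin{itemize}
\item[(PL)] If $\mathsf h\le0$ on an open interval and $\mathsf h<0$ at one of
its points, then $f$ is exponentially small in closed subsectors. If the
interval is longer than $\pi$, then $f=0$.
\end{itemize}

\subsection{State integrals attached to one value}
For a stable set $W$, let $\calI(W)$ be the group of functions $\calI_\alpha$
with $\alpha$ coming from $H_N(\calQ_{R_0}(W))$. For $v\in\calV$, call
$(v,\om)$ \emph{free} if $v+\BR_{>0}\om$ misses $\calV$. This is an open
condition on $\om$, because $\calV$ is discrete and lies in a horizontal strip.
For a free pair and small $\ve$, put
\[
 W_\ve(v,\om)=\{|\z-v|<\ve\}+\BR_{\ge0}\om,\qquad
 \calI(v,\om)=\calI(W_\ve(v,\om)).
\]
By Lemma~\ref{lem:push} this group does not depend on $\ve$. It is also locally
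constant in $\om$. To see this, apply the lemma to the inclusions of
$W_\ve(v,\om)$ and $W_\ve(v,\om')$ into $W_\ve(v,\om)+\BR_{\ge0}\om'$.

\begin{lemma}\label{lem:growth}
Let $F\in\calI(v,\om)$, $\tau_1\in H_\om$ and $\ve>0$. For every large $R$ there
is a chain $c\in C_N(\calM^\om(W_\ve(v,\om)))$, with $\pt c$ of height greater
than $R$, such that $\e(-\tau v)(F-\int_c)$ is exponentially small on
$\BR_{>0}\tau_1$. The indicator of $\e(-\tau v)F$ is at most $0$ on an open
sector containing $\overline H_\om\setminus\{0\}$.
\end{lemma}

\begin{proof}
Write $W=W_\ve(v,\om)$. The kernel of $\calQ_R(W)\to\calQ_{R_0}(W)$ is
$\calQ_R(W\cap\{\Im\z>R_0\})$, which has no homology by Lemma~\ref{lem:push}.
So $F=\calI_\alpha$ for some $\alpha\in H_N(\calQ_R(W))$. Let $c$ be a lift of
$\alpha$ to $\calM^\om(W)$.

By~\eqref{eq:bound}, the indicator of $\e(-\tau v)\int_c$ is at most $2\pi\ve$
on $H_\om$. Together with Proposition~\ref{prop:close}(ii), this bounds the
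indicator of $\e(-\tau v)(F-\int_c)$ on closed subsectors of $H_\om$,
independently of $R$. On the positive axis, which lies in $H_\om$, this
indicator tends to $-\infty$ as $R\to\infty$, by
Proposition~\ref{prop:close}(i). By~\eqref{eq:PL} it is negative at $\tau_1$ for
large $R$.

It follows that the indicator of $\e(-\tau v)F$ at $\tau_1$ is at most
$2\pi\ve$, for every $\ve$. The same argument applies to all $\om'$ near $\om$,
since $\calI(v,\om')=\calI(v,\om)$.
\end{proof}

Let $p$ be a non-degenerate critical point with value $v$, and let $r>0$ be
small. Let $T_p$ be the disc $y\in\sqrt\om\,\BR^N$, $|y|^2\le r$, in the
coordinates of Section~\ref{sec:borel}. Put
$t_\om(\tau)=\int_0^{r\om}\e(\tau\z)\widehat\Phi_p(\z)\,d\z$. Insert
Lemma~\ref{lem:psi}(b) into $F_p^\om$, expand the exponential, and compare
with~\eqref{eq:periods}. This gives
\be\label{eq:local}
 \e(-\tau v)\int_{T_p}F_p^\om\,dz=t_\om(\tau)+O(e^{-\ve|\tau|})
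\ee
in closed subsectors of $H_\om$, for some $\ve>0$.

\begin{proposition}\label{prop:thimble}
If $(v,\om)$ is free, then $\Phi_p$ is summable in the direction $\om$.
Moreover, $\e(\tau v)s_\om\Phi_p$ is the unique $F\in\calI(v,\om)$ for which
$\e(-\tau v)F-t_\om$ is exponentially small on the positive axis.
\end{proposition}

\begin{proof}
Put $W=W_\ve(v,\om)$ and $W'=W\cap\{\Im\z>\Im v\}$. For small $r$, the chain
$T_p\otimes F_p^\om$ lies in $\calM^\om(W)$ and its boundary lies in
$\calM^\om(W')$. The set $W'$ misses $\calV$. By Lemma~\ref{lem:push}, we can
add a chain of $\calM^\om(W')$ to obtain a cycle of $\calQ_{R_0}(W)$. Its
function $F$ has the required property, by~\eqref{eq:local} and
Proposition~\ref{prop:close}(i).

Now let $F$ be any such function, and let $\om'$ be near $\om$. On the positive
axis $t_{\om'}-t_\om$ is exponentially small. By Lemma~\ref{lem:growth} and
(PL), $\e(-\tau v)F-t_{\om'}$ is exponentially small in closed subsectors of
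$H_{\om'}$. So $\Phi_p$ is the Gevrey-1 expansion of $\e(-\tau v)F$ on the union
of these half planes. Watson's theorem completes the proof.
\end{proof}

\subsection{Crossing the branch points}
So far our chains have avoided the branch points $z_j\in\BZ$, and this is what
produces the values in $\calV\setminus\calV_\circ$. The integrands are
holomorphic at these points, and we now move chains across them. The key fact is
that
\be\label{eq:imgrad}
 \Im\pt_jV=\frac{B_j}{2\pi}\log|1-\e(z_j)|+(A\Im z)_j
\ee
is the same on all sheets and tends to $-\infty$ at a branch point.

\begin{proposition}\label{prop:morse}
Let $(v,\om)$ be free, with $v$ a Morse value. Then $\calI(v,\om)$ is spanned
over $\BZ$ by the functions $\e(\tau v)s_\om\Phi_p$, where $p$ runs over the
critical points with value $v$. In particular, $\calI(v,\om)=0$ if
$v\notin\calV_\circ$.
\end{proposition}

\begin{proof}
\emph{Step 1: a filtration.} Choose a non-real $\tau_1\in H_\om$ with
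$|\tau_1|=1$ such that the line $\Im(\tau_1(\z-v))=0$ meets $\calV$ only in $v$.
Put $h=\Im(\tau_1(V-v))$. For some $\ve_0>0$, the strip
$|\Im(\tau_1(\z-v))|\le2\ve_0$ also meets $\calV$ only in $v$.

Since $v$ is a Morse value, there are finitely many critical points with value
$v$ modulo $d\BZ^N$. Surround them by small balls, invariantly under $d\BZ^N$.
Outside the balls,
\be\label{eq:malg}
 (1+|z|)\,|\nabla V|\ge\ve_1>0\qquad\text{where }|h|\le2\ve_0 .
\ee
Otherwise there is a sequence along which the left side tends to $0$.
By~\eqref{eq:imgrad} it has $\Lambda\le C(1+|z|)$, so it is almost critical. By
Proposition~\ref{prop:finite}, $\Im V$ is bounded on a subsequence. The strip is
not horizontal, so $V\to v$ on that subsequence. This contradicts the assumption
that $v$ is a Morse value.

Choose a Lipschitz function $\mu$ on $\BC^N$ that tends to $+\infty$ at
infinity, is constant on the projection of each ball, and satisfies
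$|d\mu|\le C/(1+|z|)$. By~\eqref{eq:malg} there is a $C_1$ such that
$|\dot\mu|\le C_1\dot h$ along upward gradient lines of $h$ in
$|h|\le2\ve_0$. We also take $C_1\ge\sup|d\mu|$. For $\lambda>0$ and
$|t|\le\ve_0$ put
\[
 \theta_t(z)=\min\big\{\ve_0,\ \max\{t,\ (\mu(z)-\lambda)/C_1\}\big\}.
\]

The function $L$ is continuous at $0$ and $-1$, with $L(0)=L(-1)$. So for every
$z\in\BC^N$, branch points included, and every $s\in\calR F_{\ell(\om,z)}$, we
can define $h_z(s)$ as the least value of $h$ among the monomials of $s$.
Rewriting $s$ across a wall, or at a branch point, does not lower this value.
Hence the condition $h_z(s)>\theta_t(z)$ defines a sheaf $\calF_t$ on $\BC^N$.
Its sections are holomorphic for $\tau\in H_\om$. There is an $r$ such that all
the $\calF_t$ coincide over $|z|>r$.

\smallskip
\emph{Step 2: one step of the filtration.} We claim that there is a $\delta>0$
with the following property. If $t<t'\le t+\delta$ and $t,t'\ne0$, then
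$H_N(\calF_t/\calF_{t'})$ is generated by discs $T_p\otimes F_p^\om$ when
$t<0<t'$, and is zero otherwise.

By~\eqref{eq:imgrad}, we can choose a small $\rho>0$ such that $\Im\pt_jV\le-1$
where $|z|\le r+2$ and $\rho_j\le4\rho$. Take smooth functions
$\beta_j:\BC^N\to[0,1]$ supported in these sets, with $\beta_j=1$ where
$|z|\le r+1$ and $\rho_j\le3\rho$. Consider the flow
\[
 \dot z_j=-\beta_j(z)/\tau_1 .
\]
It does not increase any $a_j$, and on every sheet
\[
 \dot h=-\sum_j\beta_j\Im\pt_jV\ \ge\ \sum_j\beta_j\ \ge\ |\dot\mu|/C_1 .
\]
So moving a chain by this flow, with its coefficients fixed, preserves each
$\calF_t$. Run the flow for time $\rho$. On a trajectory that ends at a point
with $|z|\le r$ and $\rho_j\le2\rho$, we have $\beta_j=1$ throughout, so $h$
has risen by at least $\rho$. If $\delta\le\rho$, every class of
$\calF_t/\calF_{t'}$ is therefore represented by a chain over
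$E'=\{\min_j\rho_j>2\rho\}$.

Let $E''=\{\min_j\rho_j>\rho\}$ and $U_t=\{h>\theta_t\}\cap\pi^{-1}E''$. Over
$E''$, a jump raises $h$ by more than $\rho\Im(\tau_1\om)$. If $\delta$ is
smaller than this, then~\eqref{eq:graded} identifies the homology of
$\calF_t/\calF_{t'}$ over $E''$ with $H_*(U_t,U_{t'})$.

Now use the upward gradient flow of $h$ on $\Sigma$, which preserves the
conditions $h>\theta_t$. By~\eqref{eq:malg} and the non-degeneracy of the
critical points, a gradient line over $|z|\le r+1$ on which $h$ rises by at most
$2\delta$ has length $O(\sqrt\delta)$. For small $\delta$, such a line stays
over $E''$ if it starts over $E'$. The usual deformation of Morse theory thus
moves our chain, inside $U_t$, into the union of $U_{t'}$ and the ascending
discs of the critical points with $t<h<t'$. These discs are homotopic to the
$T_p$ relative to $\{h>0\}$, because $\Im(\tau_1\om)>0$. This proves the claim.

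\smallskip
\emph{Step 3: conclusion.} Let $F\in\calI(v,\om)$, and take $c$ from
Lemma~\ref{lem:growth} with $\ve<\ve_0$. For large $R$, and then large
$\lambda$, the chain $c$ lies in $\calF_{-\ve_0}$ and $\pt c$ lies in
$\calF_{\ve_0}$. Applying the claim finitely many times, we find that $c$
differs by a boundary from
\[
 \sum_pS_p\,T_p\otimes F_p^\om+c',\qquad S_p\in\BZ,\quad
 c'\in C_N(\calF_{t'}),\quad t'>0 .
\]
By Lemma~\ref{lem:psi}(c) and compactness, $\e(-\tau v)\int_{c'}$ is
exponentially small on $\BR_{>0}\tau_1$. By~\eqref{eq:local}, so is
\[
 \e(-\tau v)F-\sum_pS_p\,s_\om\Phi_p .
\]
By Lemma~\ref{lem:growth} and Proposition~\ref{prop:thimble}, this function has
indicator at most $0$ on a sector of opening greater than $\pi$. It vanishes by
(PL).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(b) and (c)}
Let $v_0,v_1,\dots,v_k$ be the points of $\calV$ on $v_0+\BR_{\ge0}\om$. In both
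(b) and (c), the points $v_1,\dots,v_k$ are Morse values. Take $\om_\pm$ so
close to $\om$ that the cone $v_0+\BR_{\ge0}\om_-+\BR_{\ge0}\om_+$ contains no
other point of $\calV$. Let $W$ be the $\ve$-neighbourhood of this cone, with
$\ve$ small.

The pairs $(v_0,\om_-)$ and $(v_i,\om_+)$ are free. The half strips
$W_\ve(v_i,\om_+)$ are disjoint subsets of $W$, and they contain $W\cap\calV$.
By Lemma~\ref{lem:push},
\[
 \calI(v_0,\om_-)\subseteq\calI(W)=\sum_{i=0}^k\calI(v_i,\om_+).
\]
By Proposition~\ref{prop:thimble} we can therefore write
\[
 \e(\tau v_0)s_{\om_-}\Phi_{p_0}=F^{(0)}+\dots+F^{(k)},\qquad
 F^{(i)}\in\calI(v_i,\om_+).
\]
For $i\ge1$ we have $\Im v_i>\Im v_0$. So $\e(-\tau v_0)F^{(i)}$ is
exponentially small on the positive axis, by Lemma~\ref{lem:growth}. The
uniqueness in Proposition~\ref{prop:thimble} then gives
$F^{(0)}=\e(\tau v_0)s_{\om_+}\Phi_{p_0}$. Proposition~\ref{prop:morse}
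evaluates the other terms. Critical points that differ by $d\BZ^N$ have the same
series up to sign, and (c) follows.

In case (b) the other terms vanish, so $s_{\om_-}\Phi_{p_0}=s_{\om_+}\Phi_{p_0}$.
This function has the Gevrey-1 expansion $\Phi_{p_0}$ on
$H_{\om_-}\cup H_{\om_+}$. Hence it is the Borel sum in the direction $\om$. The
remaining assertions of (b) follow from Proposition~\ref{prop:close}.\qed

\section{Examples}\label{sec:ex}

\subsection{Hyperbolic knots}
We recall the definition of $\Phi_K$ from~\cite[\S\S1--2]{GSW}. An ideal
triangulation gives integer matrices $\mathbf A,\mathbf B$ with
$\mathbf A\mathbf B^t$ symmetric, and an integer vector $\nu$. The shapes
$x_j\ne0,1$ of the complete structure satisfy
\[
 \mathbf A\log x+\mathbf B\log(1-1/x)=\pi i\nu .
\]
For every cusped hyperbolic three-manifold, the choices can be made so that
both $\mathbf B$ and $-\mathbf B^{-1}\mathbf A+\operatorname{diag}(1/(1-x_j))$
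are invertible~\cite[\S\S2.2--2.3]{GSW}. With $\mathbf1=(1,\dots,1)^t$, put
\[
 A=I-\mathbf B^{-1}\mathbf A,\qquad B=\mathbf1,\qquad
 u=\tfrac12(\mathbf B^{-1}\nu-\mathbf1),\qquad m=-u-\tfrac12A\mathbf1 .
\]
The gluing equations say that $V$ has a critical point $p_0$ with
$\e(z_j)=x_j$. Its Hessian is the second invertible matrix above.

Up to a factor $Ce^{\kappa\hbar}$, the series $\Phi_K$ is the normalised formal
Gaussian integral at $p_0$ of
\[
 \e\big(\tau(\tfrac12z^tAz+(u+n)\cdot z)-u\cdot z\big)
 \prod_j(\e(z_j);\tq)_\infty^{-1}.
\]
Here $n\in\BZ^N$ records the sheet of $p_0$, and each Pochhammer symbol stands
for its expansion in $\hbar$. The shift $z\mapsto z-\frac1{2\tau}\mathbf1$ turns
this integrand into that of~\eqref{eq:series}, up to another factor of the same
kind. Hence
\be\label{eq:knot}
 \Phi_K(\hbar)=C\,\tau^{N/2}e^{\kappa\hbar}\,\Phi_{p_0}(\tau)
\ee
for some $C\ne0$ and $\kappa\in\BQ$.

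\begin{proof}[Proof of Theorem~\ref{thm:knots}]
In the Borel plane, the prefactor in~\eqref{eq:knot} acts by differentiation,
by convolution with $\z^{-1/2}$, and by convolution with an entire function of
exponential type. These operations preserve summability. They also preserve
continuation along paths that avoid a discrete set containing $0$. So
Theorem~\ref{thm:main} and Remark~\ref{rem:lower} apply to $\Phi_K$. Since
$\e(\tau\z)=\exp(4\pi^2\z/\hbar)$, the usual Borel variable is $-4\pi^2\z$. The
set to be avoided is $-4\pi^2(\calV-v_0)$.
\end{proof}

Multiplying the equations $\nabla V=0$ by $\mathbf B$ shows that every critical
point solves the exponentiated gluing equations. In the same way, almost
critical sequences solve them in the limit.

\subsection{No solutions at infinity}\label{sec:noinf}
Suppose that $\Im z$ is unbounded along an almost critical sequence, and let $b$
be a limit of $\Im z/|\Im z|$ on a subsequence with $|\Im z|\to\infty$.
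By~\eqref{eq:imgrad},
\[
 (Ab)_j=0\ \text{ if }b_j>0,\qquad(Ab)_j=B_jb_j\ \text{ if }b_j<0,\qquad
 (Ab)_j\ge0\ \text{ if }b_j=0 .
\]
If this piecewise linear system has no non-zero real solution, then $\Im z$ is
bounded. By~\eqref{eq:imgrad} the $\rho_j$ are then bounded below. In this case
$\calV_\circ$ is exactly the set of critical values of $V$.

For $N=1$ the condition is $A\notin\{0,B\}$. The family of~\cite{FW} consists of
the positive integers $A\ne B$, with $u=A/2$ and $m=0$, up to the shift of $z$
used above. There the ends of the contour can be turned into sectors of Gaussian
decay, so each $\calI_n^\ve$ converges as $\ve\to0$. Theorem~\ref{thm:main} thus
recovers their description of the Borel sums. It also shows that the values of
$V$ at the branch points, which~\cite{FW} must exclude, never produce a Stokes
ray by themselves. One instance of this was found in~\cite[\S4.2]{FW}, for
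$(A,B)=(4,1)$.

\appendix

\section{Critical values at infinity}

\begin{proposition}\label{prop:finite}
Every weakly critical sequence has a subsequence along which $V$ converges in
$\BC/\BZ$. Only finitely many limits occur.
\end{proposition}

\begin{proof}
The quotient $Y=E/d\BZ^N$ is a smooth affine variety with coordinates
$\e(z_j/d)$. The functions $x_j=\e(z_j)$ and $r_j=\e(\pt_jV)$ are units on $Y$.
By resolution of singularities, there is a smooth compactification
$\overline Y$ with normal crossing boundary on which all $x_j$ and $r_j$ are
morphisms to $\mathbb P^1$. For $J\subseteq\{1,\dots,N\}$, consider the compact
set
\[
 Z_J=\{x_j=1\text{ for }j\in J,\quad r_j=1\text{ for }j\notin J\}
 \subseteq\overline Y .
\]

Take a small polydisc $\Delta$ centred at a point of $Z_J$, with boundary
divisor $t_1\cdots t_k=0$. Use the principal values of the $\log t_i$, and
choose corresponding branches of $z$ and of $V$. Call the latter $f$. Each $z_j$
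and each $\pt_jf$ is a holomorphic function plus a real combination of the
$\log(t_i)/2\pi i$. In particular their real parts are bounded. We can choose
$f$ and integers $\ell_j$ so that the functions
\[
 \phi_j=z_j-\ell_j\quad(j\in J),\qquad\phi_j=\pt_jf\quad(j\notin J)
\]
are holomorphic on $\Delta$ and vanish on $Z_J\cap\Delta$. Put
$\widetilde f=f-\sum_{j\notin J}z_j\phi_j$. Then
\[
 d\widetilde f=\sum_{j\in J}\pt_jf\,d\phi_j-\sum_{j\notin J}z_j\,d\phi_j
 =\sum_i\log t_i\,dg_i+\sum_jh_j\,d\phi_j ,
\]
where the $h_j$ are holomorphic and the $g_i$ are constant linear combinations
of the $\phi_j$.

This form is closed, so $\sum_i(dt_i/t_i)\wedge dg_i$ is holomorphic. Taking
residues shows that $g_i$ is constant on $t_i=0$. It vanishes at the centre, so
$t_i$ divides $g_i$. Hence $H=\widetilde f-\sum g_i\log t_i$ extends
holomorphically to $\Delta$, with
\[
 dH=\sum_jh_j\,d\phi_j-\sum_i(g_i/t_i)\,dt_i .
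\]
On an irreducible component of $Z_J\cap\Delta$, every $\phi_j$ vanishes. For
each $i$, either $t_i$ or $g_i/t_i$ also vanishes identically there. So $H$ is
constant on the component, and after shrinking $\Delta$ it takes finitely many
values on $Z_J\cap\Delta$. Moreover $\widetilde f$ tends to $H(y)$ at each
$y\in Z_J\cap\Delta$. Cover every $Z_J$ by finitely many such polydiscs.

Now take a weakly critical sequence. Pass to a subsequence that converges to
some $y\in\overline Y$, and let $J=\{j:x_j(y)=1\}$. For $j\notin J$, the
quantity $\rho_j$ is bounded below, so $\Lambda\pt_jV\to0$. Thus $y\in Z_J$.
After translations by $d\BZ^N$, the sequence lies over the chosen branch of $z$
in one of our polydiscs. There $V\equiv f+n\cdot z$ modulo $\BZ$, with
$n_j=\pt_jV-\pt_jf\in\BZ$.

For $j\notin J$ we have $n_j\to0$, so eventually $n_j=0$. Also
$z_j\phi_j\to0$, because $|z_j|\le C\Lambda$. For $j\in J$, taking real parts
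gives $|n_j|\le|\pt_jV|+C$, while $|\phi_j|=\rho_j\to0$. So $n_jz_j\equiv
n_j\phi_j\to0$ modulo $\BZ$. Therefore $V\to H(y)$ in $\BC/\BZ$.
\end{proof}

\section{Estimates for Faddeev's dilogarithm}

\begin{lemma}\label{lem:psi}
Write $z=a+\om b$, and let $|\tau|\ge1$ lie in a closed subsector of $H_\om$.
\begin{enumerate}
\item[(a)] If $-1\le a\le0$ and $\dist(z,\BZ)\ge\delta$, then
$|\psi(z;\tau)|\le C|\e(\tau L(z))|$. The constant is locally uniform in $\om$.
\item[(b)] Let $z^*\ne-1$ have $-1\le a<0$. For small $r$ there is an $\ve>0$
such that, for $z$ near $z^*$,
\[
 \log\psi(z;\tau)=2\pi i\tau L(z)+\int_0^{r\om}\e(\tau\xi)G(z,\xi)\,d\xi
 +O(e^{-\ve|\tau|}).
\]
\item[(c)] Let $z^*$ have $-1\le a<0$, where $z^*=-1$ is allowed. For every
$\ve>0$ we have $|\psi(z;\tau)|\le Ce^{\ve|\tau|}|\e(\tau L(z^*))|$ on a
neighbourhood of $z^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
In our variables, \cite[Thm.~1.3]{GK} states that
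\[
 \log\psi(z;\tau)=2\pi i\tau L(z)+\int_0^{\om\infty}\e(\tau\xi)G(z,\xi)\,d\xi
\]
for $\om=i$, $\tau>0$ and $-1<\Re z<0$. Rotate the ray with $z$ real, and then
continue analytically. This gives the formula for every $\om$, with
$\tau\in H_\om$ and $-1<a<0$. By~\eqref{eq:G}, the integral equals
\[
 \sum_{n\ne0}\frac{(-1)^n}n\int_z^{\operatorname{sgn}(n)\om\infty}
 \e(n\tau(w-z))\,g(w)\,dw .
\]
Deform each path as follows. It runs straight for a length $r\le\delta/2$, then
tilts by a small fixed angle until it reaches the middle of the strip, and then
runs straight again. The new paths stay uniformly away from $\BZ$. This remains
true for $z$ on the boundary of the strip, or slightly beyond it. On the paths
$g$ is bounded, and $|\e(n\tau(w-z))|\le e^{-\kappa|n\tau|s}$, where $s$ is arc
length and $\kappa>0$ is fixed. So the $n$-th term is $O(n^{-2}|\tau|^{-1})$,
which gives (a). The part of it with $s\ge r/|n|$ is
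$O(n^{-2}e^{-\kappa r|\tau|})$, which gives (b).

For $z^*\ne-1$, (c) follows from (b). For $z^*=-1$, consider a small circle
around $-1$. On the half with $a\ge-1$ the bound follows from (a). On the other
half it follows from (a) and~\eqref{eq:fe}, since $L(0)=L(-1)$. As $\psi$ is
holomorphic inside the circle, the maximum principle applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} J.~E.~Andersen and R.~Kashaev, \emph{A TQFT from quantum
Teichm\"uller theory}, Comm. Math. Phys. \textbf{330} (2014), 887--934.
\bibitem{Bo} R.~P.~Boas, \emph{Entire functions}, Academic Press, 1954.
\bibitem{DG} T.~Dimofte and S.~Garoufalidis, \emph{The quantum content of the
gluing equations}, Geom. Topol. \textbf{17} (2013), 1253--1315.
\bibitem{Fa} V.~Fantini, lectures at IPhT (11 December 2025) and IHES (2 June
2026), announcing work with J.~E.~Andersen, M.~Kontsevich and C.~Wheeler.
\bibitem{FW} V.~Fantini and C.~Wheeler, \emph{Summability for state integrals of
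hyperbolic knots}, arXiv:2410.20973.
\bibitem{Ga} S.~Garoufalidis, \emph{Chern--Simons theory, analytic continuation
and arithmetic}, arXiv:0711.1716.
\bibitem{GGM} S.~Garoufalidis, J.~Gu and M.~Mari\~no, \emph{The resurgent
structure of quantum knot invariants}, Comm. Math. Phys. \textbf{386} (2021),
469--493.
\bibitem{GK} S.~Garoufalidis and R.~Kashaev, \emph{Resurgence of Faddeev's
quantum dilogarithm}, arXiv:2008.12465.
\bibitem{GSW} S.~Garoufalidis, M.~Storzer and C.~Wheeler, \emph{Perturbative
invariants of cusped hyperbolic 3-manifolds}, arXiv:2305.14884.
\bibitem{Hi} K.~Hikami, \emph{Generalized volume conjecture and the
$A$-polynomials: the Neumann--Zagier potential function as a classical limit of
the partition function}, J. Geom. Phys. \textbf{57} (2007), 1895--1940.
\bibitem{KS} M.~Kontsevich and Y.~Soibelman, \emph{Analyticity and resurgence in
wall-crossing formulas}, Lett. Math. Phys. \textbf{112} (2022).
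\bibitem{KOS} K.~Kurdyka, P.~Orro and S.~Simon, \emph{Semialgebraic Sard theorem
for generalized critical values}, J. Differential Geom. \textbf{56} (2000),
67--92.
\bibitem{MS} C.~Mitschi and D.~Sauzin, \emph{Divergent series, summability and
resurgence I}, Lecture Notes in Math. 2153, Springer, 2016.
\bibitem{Sa} D.~Sauzin, \emph{Nonlinear analysis with resurgent functions},
arXiv:1212.4477.
\end{thebibliography}
\end{document}
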